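\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{a4wide,amsmath,amssymb,mathtools,esint,bm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defn}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\newcommand{\vel}{\bm{v}}
\newcommand{\bJ}{\bm{J}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Absence of pure phases]{Absence of pure phases in Cahn--Hilliard models\\ with degenerate mobility}
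\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Cahn--Hilliard equation with Flory--Huggins entropy and linearly degenerate mobility has no free boundaries. In dimension $d\le3$, for every weak solution in which both constituents are present, the set of pure phases has Lebesgue measure zero at every positive time, and $(d-1)$-dimensional Hausdorff measure zero at almost every time. Hence the speed of propagation is infinite, the chemical potential is defined almost everywhere, and the diffusion law holds pointwise. No smallness, positivity of the data, or energy inequality is assumed, and drifts of class $L^2_tL^6_x$ are allowed. The result applies to the solutions of Elliott and Garcke, and to the Navier--Stokes Cahn--Hilliard Allen--Cahn model of Pietschmann, Tretmans and Zamponi for two constituents whose mobility does not depend on the state of matter.
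\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The active layer of an organic solar cell is produced by drying a solution whose components demix as the solvent evaporates. Phase-field models of this process~\cite{RJEBH21,RonHar22} combine the Flory--Huggins free energy with mobilities that vanish together with the volume fractions. Pietschmann, Tretmans and Zamponi~\cite{PTZ} recently derived and analyzed a model of this kind that includes the Navier--Stokes equations and an Allen--Cahn equation for evaporation. Their weak solutions are allowed to contain regions from which a constituent is completely absent. In such a region the chemical potential has no meaning, and the diffusion law has to be replaced by a variational identity. One would like to know whether these regions actually occur.

The question arises already for the basic model
\begin{equation}\label{eq.basic}
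\pa_tu=\Div\big(u(1-u)\nabla\mu\big),\qquad \mu=-\beta\Delta u+\log\frac{u}{1-u}+\chi(1-2u).
\end{equation}
Near $u=0$ it behaves like $\pa_tu+\beta\Div(u\nabla\Delta u)=\Delta u$. The fourth-order term is a thin-film operator, which propagates supports at finite speed. The Laplacian, on its own, would fill any vacuum instantly. Neither term is of lower order, since the equation is invariant under $u\mapsto r^{-2}u(rx,r^2t)$, and there is no comparison principle.

In this work we show that the Laplacian prevails. For every weak solution of \eqref{eq.basic} with mean value in $(0,1)$, and more generally in the presence of a rough drift,
\begin{itemize}
\item $0<u(\cdot,t)<1$ almost everywhere, for \emph{every} $t>0$, even if the initial datum equals $0$ or $1$ on open sets;
\item for almost every $t$, the set $\{u(\cdot,t)\in\{0,1\}\}$ has zero surface measure;
\item the chemical potential is finite almost everywhere, and the flux is given by the original diffusion law;
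\item a pure phase cannot be approached faster than quadratically in space.
\end{itemize}
The precise statement is Thm.~\ref{thm.main}.

Weak solutions to \eqref{eq.basic} were constructed in~\cite{Yin92} in one dimension and by Elliott and Garcke~\cite{EG96} in general. A variational construction is given in~\cite{LMS12}, and degenerate models with flow or cross-diffusion are treated in~\cite{ADG13,EMP21,PTZ}. If the mobility $m$ vanishes at least quadratically, the entropy defined by $S''=1/m$ is infinite at the pure phases. These then have measure zero, provided the initial entropy is finite~\cite{BF90,EG96}. For the linear degeneracy in \eqref{eq.basic} this entropy is bounded, and the argument gives nothing. The resulting lack of a chemical potential is emphasized in~\cite{CGR26}. In~\cite{CGGGR26}, the almost everywhere strict bounds are proved for a relaxation of \eqref{eq.basic}, in which $\pa_tu$ is replaced by $\pa_t(u+\eps\mu)$ and $\mu(0)\in L^2$. That paper also records that only the non-strict bounds of~\cite{EG96} are known for \eqref{eq.basic} itself.

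Supports have been studied in much more detail for thin-film equations. Finite speed of propagation is proved in~\cite{Ber96,BDGG98}, and equations with additional nonlinear second-order terms are considered in~\cite{DGS01,NS10,Utl26}. Two ideas from this theory are used below. The first is the family of power-law entropies of~\cite{BBD95,BP96}, in the multidimensional and local forms of~\cite{DGG98,BDGG98}. The second is Fischer's use of weighted integrals to force a support to move~\cite{Fis13}. Our Lemma~\ref{lem.back} is also related to the propagation of smallness across scales in the theory of waiting times~\cite{DGG01,DF22}, with the direction of time reversed.

In summary, the literature provides existence of weak solutions and, for stronger degeneracies or modified equations, almost everywhere positivity. We are not aware of a result that excludes pure regions for \eqref{eq.basic}. Our proof has three parts. First, if $u(\cdot,t_0)$ vanishes faster than quadratically at $x_0$, then $u$ vanishes identically in a backward paraboloid with vertex $(x_0,t_0)$. This substitute for the strong maximum principle is the main new ingredient. It is obtained from a Hopf-type barrier for the mass and a superlinear iteration. Second, the entropy $\int\sqrt u$, which is the endpoint of the admissible family, shows that almost every zero with respect to surface measure is of this kind. Third, a front consisting of such zeros would have infinite speed at a set of times of positive measure, which is impossible.

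Our method does not cover three or more constituents, nor mobilities that depend on the vapor order parameter. It does not give an $L^p$ bound for $\mu$ either.

The paper is arranged as follows. Section~\ref{sec.model} describes the model and its weak formulation. Section~\ref{sec.analysis} contains the local estimates, the main theorem and its proof. The entropy inequalities are proved in Appendix~\ref{app.entropy}, and two measure-theoretic lemmas in Appendix~\ref{app.aux}.

\section{The model}\label{sec.model}

\subsection{Notation and assumptions}\label{ss.ass}
Let $\Omega\subset\R^3$ be a bounded, connected Lipschitz domain and $Q_T=\Omega\times(0,T)$. Lower dimensions are discussed in Remark~\ref{rem.main}. We write $|\cdot|$ for Lebesgue measure, $\cH^k$ for Hausdorff measure, and $\fint$ for averages. Integrals with no indicated domain are taken over $\Omega$.

Two constituents with volume fractions $u$ and $1-u$ evolve according to
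\begin{equation}\label{eq.model}
\pa_tu+\vel\cdot\nabla u+\Div\bJ=0,\qquad \bJ=-m(u)\nabla\mu,\qquad
\mu=-\beta\Delta u+F'(u)+g(u)+G,
\end{equation}
with no flux through $\pa\Omega$. Here $\beta,N_1,N_2>0$, and we assume
\begin{gather}
F(s)=\frac{s\log s}{N_1}+\frac{(1-s)\log(1-s)}{N_2},\qquad g\in C^1([0,1]),\label{hp.F}\\
m(s)=s(1-s)b(s),\qquad b\in C^2([0,1]),\quad b>0,\label{hp.m}\\
\vel\in L^2(0,T;L^6_\sigma(\Omega)),\qquad G\in L^2(0,T;W^{1,6}(\Omega)).\label{hp.v}
\end{gather}
The subscript $\sigma$ means that $\vel$ is divergence-free with zero normal trace. The fields $\vel$ and $G$ are otherwise arbitrary, so they may be coupled to $u$ through further equations.

The letters $c,C$ denote positive constants that depend only on $\beta,N_1,N_2,b,g$. Any further dependence is shown by a subscript.

\subsection{Weak formulation of the system}
The diffusivity $a=m(F''+g')$ extends continuously to $[0,1]$. It satisfies $a(0)=b(0)/N_1>0$ and $|a(s)-a(0)|\le Cs$.

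\begin{defn}[Weak solution to \eqref{eq.model}]\label{def.weak}
A pair $(u,\bJ)$ is a \emph{weak solution} if $0\le u\le1$,
\[
u\in L^\infty(0,T;H^1(\Omega))\cap L^2(0,T;H^2(\Omega))\cap H^1(0,T;(H^1(\Omega))'),\qquad \bJ\in L^2(Q_T;\R^3),
\]
and, for all $\varphi\in L^2(0,T;H^1(\Omega))$ and $\Psi\in C_c^\infty(Q_T;\R^3)$,
\begin{align}
\int_0^T\langle\pa_tu,\varphi\rangle\dd t&=\int_{Q_T}(\bJ+u\vel)\cdot\nabla\varphi,\label{weak.u}\\
\int_{Q_T}\bJ\cdot\Psi&=-\int_{Q_T}\Big(\beta\Delta u\,\Div(m(u)\Psi)+\big(a(u)\nabla u+m(u)\nabla G\big)\cdot\Psi\Big).\label{weak.J}
\end{align}
\end{defn}

We always use the representative $u\in C([0,T];L^2(\Omega))$. The mean $\overline u=\fint_\Omega u(t)$ is independent of $t$. Moreover, $\nabla u\in L^2(0,T;L^6(\Omega))\cap L^4(Q_T)$ by the Sobolev and Gagliardo--Nirenberg inequalities.

\begin{rem}\label{rem.models}
For $\vel=0$, $G=0$, the solutions of~\cite{EG96} satisfy Def.~\ref{def.weak} after an affine change of the unknown.

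The same is true of the weak solutions defined in~\cite[Subsection~3.3]{PTZ} when $n=2$ and the liquid and vapor mobilities both equal $m$. The slow-mode mobility $D_1D_2s(1-s)/(D_1s+D_2(1-s))$ is of the form \eqref{hp.m}. In this case $u=\phi_1$, $\beta=\beta_1+\beta_2$, $\vel\in L^2(0,T;H^1_\sigma(\Omega))$, and $G$ is a $C^2$ function of $u$ and of the bounded order parameter $\Phi_v\in L^2(0,T;H^2(\Omega))$. Thus \eqref{hp.v} holds. The flux is defined there by $\int\bJ\cdot\Psi=\int(\mu_1-\mu_2)\Div(m(u)\Psi)$, where the integrand vanishes on the pure phases. This becomes \eqref{weak.J} after an integration by parts, which is justified by the regularity $\sqrt u,\sqrt{1-u}\in L^2(0,T;H^1(\Omega))$ required in~\cite{PTZ}.
\end{rem}

\subsection{Reduction to an equation with drift}
The function $1-u$ is a weak solution to a problem of the same form, with $N_1$ and $N_2$ exchanged. It is therefore enough to study the zeros of $u$. Set
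\[
Y=\frac{\bJ+a(u)\nabla u+m(u)\nabla G}{a(0)},\qquad
V=\frac1{a(0)}\Big(\vel-\frac{m(u)}u\nabla G-\frac{a(u)-a(0)}u\nabla u\Big),
\]
where the quotients by $u$ are taken to be zero on $\{u=0\}$. We rescale time by the factor $a(0)$ and replace $b$ by $\beta b/a(0)$, keeping the notation. Then $Y\in L^2(Q_T)$ and
\begin{equation}\label{eq.red}
\pa_tu+\Div(Y+uV)=\Delta u,\qquad \int Y\cdot\Psi=-\int\Delta u\,\Div(m(u)\Psi).
\end{equation}
By density, the second identity holds for a.e.\ $t$ and all compactly supported $\Psi\in H^1(\Omega;\R^3)$. The drift satisfies
\begin{equation}\label{hp.V}
|V|\le V_0+C|\nabla u|,\qquad V_0:=C(|\vel|+|\nabla G|)\in L^2(0,T;L^6(\Omega)).
\end{equation}

\section{Analysis}\label{sec.analysis}

Throughout this section $u$ is a fixed weak solution. Differential inequalities in time are meant in the sense of distributions. Expressions of the form $u^{-p}|\nabla u|^q$ are set to zero on $\{u=0\}$, where $\nabla u=0$ a.e.

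\subsection{Preliminary considerations}
The equation enters the analysis through the following three facts, which are proved in Appendix~\ref{app.entropy}.

\begin{prop}[Mass and entropy balances]\label{prop.ent}
Let $0\le\varphi\in C_c^3(\Omega)$.
\begin{enumerate}
\item The local mass satisfies
\begin{equation}\label{mass.0}
\Big|\ddt\int u\varphi-\int u\Delta\varphi\Big|\le C\int\Big(\big(u|V|+|\nabla u|^3\big)|\nabla\varphi|+|\nabla u|^2|D^2\varphi|+u|\nabla u||D^3\varphi|\Big).
\end{equation}
\item It holds that $u^{1/4}\in L^2(0,T;H^1_{\rm loc}(\Omega))$.
\item For each $K\ge1$ there is $S_K\in C([0,1])$ with $cs^{2/3}\le S_K(s)\le C(s^{2/3}+Ks)$ such that
\begin{align}\label{ent.K}
\ddt\int S_K(u)\varphi\ge{}& c\int\varphi\Big(u^{-4/3}|\nabla u|^2+(u^{-7/3}+K)|\nabla u|^4\Big)-C\int(u^{2/3}+Ku)|\Delta\varphi|\\
&-CK\int u^{2/3}\Big(|V|^2\varphi+|V||\nabla\varphi|+|\nabla u||D^3\varphi|\Big)\notag\\
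&-CK\int\Big(u^{-1/3}|\nabla u|^2|D^2\varphi|+u^{-4/3}|\nabla u|^3|\nabla\varphi|\Big).\notag
\end{align}
All terms on the right are integrable in time. For a.e.\ $t$ we have $u^{1/3}\in H^1_{\rm loc}(\Omega)$ and $u^{5/12}\in W^{1,4}_{\rm loc}(\Omega)$, with gradients given by the chain rule.
\end{enumerate}
\end{prop}

The exponent $2/3$ is chosen so that $\int u^{2/3}V_0^2\le\|V_0\|_{L^6}^2(\int u)^{2/3}$. The parameter $K$ will make the cubic term in \eqref{mass.0} small compared with the dissipation.

We collect the terms in \eqref{mass.0} that perturb the heat equation in the \emph{flux density at scale} $r$,
\[
\ff_r=\frac{uV_0+|\nabla u|^3}{r}+\frac{|\nabla u|^2}{r^2}+\frac{u^2}{r^4}.
\]
Suppose that $\Theta\ge0$ and $0<d\le1$ are functions with $|D^j\varphi|\le\Theta d^{-j}$ on $\{\varphi>0\}$ for $j=1,2,3$. Then \eqref{mass.0} and \eqref{hp.V} give
\begin{equation}\label{mass}
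\Big|\ddt\int u\varphi-\int u\Delta\varphi\Big|\le C\int_{\{\varphi>0\}}\Theta\,\ff_d .
\end{equation}

\subsection{A priori estimates}
In this subsection $B_\rho=B_\rho(y)$ are concentric balls, $0<r\le1$, $B_{3r}\Subset\Omega$, and
\[
\gamma_r(t)=\|V_0(t)\|^2_{L^6(B_{2r})}.
\]
We fix $\zeta\in C_c^\infty(B_{2r})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_r$, and $|D^j\zeta|\le Cr^{-j}$ for $j\le3$. For $K\ge1$ let
\[
E=\int S_K(u)\zeta^{10},\qquad \cD_2=\int\zeta^{10}u^{-4/3}|\nabla u|^2,\qquad \cD_4=\int\zeta^{10}(u^{-7/3}+K)|\nabla u|^4,
\]
and $\cD=\cD_2+\cD_4$. The function $E$ is continuous and, by \eqref{ent.K}, of bounded variation.

\begin{lemma}\label{lem.loc}
Let $X>0$ be a continuous function on a time interval, with $\int_{B_{2r}}u(t)\le X(t)$. Put $\xi=X/r^5$ and $\cR=X^{2/3}/r$. Then, on this interval,
\begin{align}
E'&\ge c\cD-C\cR-C_K\big(\xi\cR+\gamma_rX^{2/3}\big),\label{loc.E}\\
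\int_{B_r}\ff_r&\le\frac{X^{1/3}}r\Big(CK^{-3/7}(\cD+\cR)+C_K\big(\xi\cR+\gamma_rX^{2/3}\big)\Big),\label{loc.f}\\
\int_{B_r}u^2&\le C\min\big\{(\cD_2+\cR)^3,\ X^{7/6}(\cD_4+\xi\cR)^{1/2}\big\}.\label{loc.u2}
\end{align}
\end{lemma}

\begin{proof}
Let $p=r^{-4}\int\zeta^6u^{5/3}$ and $q=\int\zeta^{18}u^3$. We apply the Gagliardo--Nirenberg inequality
\[
\int_{\R^3}|w|^{36/5}\le C\Big(\int_{\R^3}|w|^{12/5}\Big)^{4/3}\int_{\R^3}|\nabla w|^4
\]
to $w=\zeta^{5/2}u^{5/12}$ and obtain $q\le CX^{4/3}(\cD_4+p)$. By H\"older's inequality,
\[
p\le r^{-4}q^{1/3}X^{2/3}\le C(\xi\cR)^{2/3}(\cD_4+p)^{1/3}.
\]
Hence, for every $\nu\in(0,1)$,
\begin{equation}\label{pq}
p\le\nu\cD_4+C_\nu\xi\cR,\qquad q\le CX^{4/3}\cW,\qquad\text{where }\cW:=\cD_4+\xi\cR.
\end{equation}

Take $\varphi=\zeta^{10}$ in \eqref{ent.K}, so that $|D^j\varphi|\le Cr^{-j}\zeta^{10-j}$. The three error terms containing $\nabla u$ are bounded by
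\[
CK\big(\cD_4^{1/4}p^{3/4}+\cD_4^{1/2}p^{1/2}+\cD_4^{3/4}p^{1/4}\big).
\]
Since $r^{-2}\int_{B_{2r}}u^{2/3}\le C\cR$, the two terms containing $V$ are bounded by $C\cR+CK^2\int u^{2/3}|V|^2\varphi$. From \eqref{hp.V}, $u\le1$ and $r\le1$ we get
\[
\int u^{2/3}|V|^2\varphi\le2\gamma_rX^{2/3}+C\cD_4^{1/2}p^{1/2}.
\]
The remaining error term is at most $C\cR+CKX/r^2$, and $KX/r^2\le K\xi^{1/3}\cR\le\cR+K^3\xi\cR$. Young's inequality and \eqref{pq}, with $\nu$ small depending on $K$, yield \eqref{loc.E}.

The first bound in \eqref{loc.u2} is Sobolev's inequality for $u^{1/3}$ on $B_r$. The second follows from $\int_{B_r}u^2\le X^{1/2}q^{1/2}$.

Finally, we use H\"older's inequality, the bound $\|u\|_{L^{6/5}}\le\|u\|_{L^1}^{2/3}\|u\|_{L^2}^{1/3}$, and $u^{-7/3}+K\ge K^{4/7}u^{-1}$, to find
\begin{align*}
r^{-1}\int_{B_r}uV_0&\le Cr^{-1}X^{1/3}\,(\gamma_rX^{2/3})^{1/2}(\cD_2+\cR)^{1/2},\\
r^{-1}\int_{B_r}|\nabla u|^3&\le r^{-1}K^{-3/7}\cD_4^{3/4}q^{1/4}\le Cr^{-1}X^{1/3}\,K^{-3/7}\cW,\\
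r^{-2}\int_{B_r}|\nabla u|^2&\le r^{-2}\cD_4^{1/2}X^{1/6}q^{1/3}\le Cr^{-1}X^{1/3}\,(\xi\cR)^{1/6}\cW^{5/6},\\
r^{-4}\int_{B_r}u^2&\le Cr^{-1}X^{1/3}\,(\xi\cR)^{1/2}\cW^{1/2}.
\end{align*}
Young's inequality gives \eqref{loc.f}.
\end{proof}

The quantity $\xi$ is the scale-invariant size of $u$. When it is small, the flux is controlled linearly by the mass, up to a time derivative.

\begin{lemma}\label{lem.small}
For every $\delta\in(0,1)$ there are $\eps_\delta\in(0,1)$ and $\Lambda_\delta\ge1$ with the following properties.
\begin{enumerate}
\item If $X>0$ is a constant and $\int_{B_{2r}}u\le X\le\eps_\delta r^5$ on a compact time interval $I$, then
\[
\int_I\int_{B_r}\ff_r\le X\Big(1+\frac{|I|}{r^2}+\frac{\Lambda_\delta}r\int_I\gamma_r\Big).
\]
\item There is a continuous function $H$ of time such that, on the relatively open set where $\int_{B_{3r}}u<\eps_\delta r^5$, we have $0\le H\le\delta\int_{B_{3r}}u$ and
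\begin{equation}\label{small.H}
\int_{B_r}\ff_r\le H'+C\delta\int_{B_{3r}}\Big(\ff_r+\frac u{r^2}\Big)+\frac{\Lambda_\delta\gamma_r}r\int_{B_{3r}}u.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{loc.E} to eliminate $\cD$ from \eqref{loc.f}. If $K^3\xi\le1$, then $E\le C(rX^{2/3}+KX)\le CrX^{2/3}$. Choose first $K$ large and then $\eps_\delta$ small. For $X\le\eps_\delta r^5$, a suitable multiple $\widetilde E=CK^{-3/7}E/r$ then satisfies
\begin{equation}\label{small.E}
0\le\widetilde E\le\delta X^{2/3},\qquad \int_{B_r}\ff_r\le X^{1/3}\widetilde E'+\frac{\delta X}{r^2}+\frac{\Lambda_\delta\gamma_rX}r.
\end{equation}
For constant $X$, integration gives (1).

For (2), let $M=\int u\zeta_1$, where $\zeta_1$ is a standard cutoff supported in $B_{3r}$ and equal to $1$ on $B_{2r}$. By \eqref{mass}, $M$ is absolutely continuous and $|M'|\le C\int_{B_{3r}}(\ff_r+r^{-2}u)$. On any compact subinterval of the set in question, we apply \eqref{small.E} with $X=M+\varsigma$, where $\varsigma>0$ is small. The product rule gives
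\[
X^{1/3}\widetilde E'=(X^{1/3}\widetilde E)'-\tfrac13X^{-2/3}\widetilde E\,M'\le(X^{1/3}\widetilde E)'+\delta|M'|.
\]
Letting $\varsigma\to0$ proves the claim with $H=M^{1/3}\widetilde E$.
\end{proof}

The next lemma transfers information from a single time to earlier times. It requires no smallness of $\xi$.

\begin{lemma}\label{lem.back}
There is $\theta\in(0,1)$ with the following property. Let $X>0$ be a constant and let $I=[t_0-\theta r^2/(1+\xi),t_0]\subset(0,T]$, where $\xi=X/r^5$. If
\[
\sup_I\int_{B_{2r}}u\le X,\qquad\int_I\gamma_r\le\theta r,\qquad\int_{B_{2r}}u(t_0)^{2/3}\le\theta rX^{2/3},
\]
then $\sup_I\int_{B_{r/2}}u\le4^{-7}X$.
\end{lemma}

\begin{proof}
Take $K=1$. We have $|I|(1+\xi)\cR=\theta rX^{2/3}$ and $E(t_0)\le C\theta rX^{2/3}$. Integrating \eqref{loc.E} from $t\in I$ to $t_0$ gives
\begin{equation}\label{back.1}
\sup_I\int_{B_r}u^{2/3}+\int_I\cD\le C\theta rX^{2/3}.
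\end{equation}
Then \eqref{loc.f} yields $\int_I\int_{B_r}(\ff_r+r^{-2}u)\le C\theta X$. Let $\zeta_0$ be a standard cutoff supported in $B_r$ and equal to $1$ on $B_{r/2}$. By \eqref{mass}, the oscillation of $\int u\zeta_0$ over $I$ is at most $C\theta X$.

By \eqref{back.1}, there is $t_*\in I$ at which \eqref{loc.u2} holds and $\cD(t_*)\le C(1+\xi)\cR$. We use the first bound in \eqref{loc.u2} if $\xi\le1$, and the second if $\xi>1$. In both cases $\int_{B_r}u(t_*)^2\le CX^2r^{-3}$. Therefore
\[
\int_{B_r}u(t_*)\le\Big(\int_{B_r}u(t_*)^{2/3}\Big)^{3/4}\Big(\int_{B_r}u(t_*)^2\Big)^{1/4}\le C\theta^{3/4}X.
\]
Hence $\sup_I\int u\zeta_0\le C\theta^{3/4}X$, and it remains to take $\theta$ small.
\end{proof}

\subsection{Absence of pure phases}
We can now state the main result.

\begin{theo}[Absence of pure phases]\label{thm.main}
Assume \eqref{hp.F}--\eqref{hp.v}. Let $(u,\bJ)$ be a weak solution in the sense of Def.~\ref{def.weak} with $0<\overline u<1$, and let $\mathcal P(t)=\{x\in\Omega:u(x,t)\in\{0,1\}\}$.
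\begin{enumerate}
\item For every $t\in(0,T]$ it holds that $|\mathcal P(t)|=0$.
\item For a.e.\ $t$, the function $u(t)$ is continuous and $\cH^2(\mathcal P(t))=0$. The chemical potential in \eqref{eq.model} belongs to $H^1_{\rm loc}(\Omega\setminus\mathcal P(t))$, and $\bJ=-m(u)\nabla\mu$ a.e.\ in $\Omega$.
\item There is $\eps_0>0$, depending only on $\beta,N_1,N_2,b,g$, such that for a.e.\ $t$ and every $x\in\Omega$,
\[
\limsup_{r\to0}\frac1{r^2}\fint_{B_r(x)}u(t)\ge\eps_0,\qquad\limsup_{r\to0}\frac1{r^2}\fint_{B_r(x)}(1-u(t))\ge\eps_0.
\]
If $\vel=0$ and $G=0$, this holds for every $t\in(0,T]$.
\end{enumerate}
\end{theo}

\begin{cor}[Uniform estimate]\label{cor.unif}
Fix $\Omega$, $T$ and $\beta,N_1,N_2,b,g$. For all $t_1,M,\eta>0$ there is $\eps>0$ such that
\[
\big|\{x\in\Omega:m(u(x,t))\le\eps\}\big|\le\eta\qquad\text{for all }t\in[t_1,T],
\]
whenever $(u,\bJ)$ is a weak solution with $1/M\le\overline u\le1-1/M$, and the norms in \eqref{hp.v} and Def.~\ref{def.weak} are at most $M$.
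\end{cor}

\begin{rem}\label{rem.main}
A solution in dimension $d=1$ or $2$ can be extended to $\Omega\times(0,1)^{3-d}$, independently of the new variables. So the theorem holds in these dimensions too, and Eilenberg's coarea inequality turns (2) into $\cH^{d-1}(\mathcal P(t))=0$. For $d=1$, this means that $\mathcal P(t)$ is empty for a.e.\ $t$.

The entropy of mixing cannot be omitted. If $F=0$ and $g(s)=-\beta s$, then $\frac12(1+\sin x_1)$, continued by $0$ and $1$ outside $|x_1|\le\pi/2$, is a stationary weak solution.
\end{rem}

The proof of Thm.~\ref{thm.main} rests on the following substitute for the strong maximum principle. Let $Z(t)=\{x\in\Omega:u(x,t)=0\}$. We call $(x_0,t_0)\in\Omega\times(0,T]$ \emph{admissible} if
\begin{equation}\label{adm}
\lim_{r\to0}\frac1r\int_{t_0-r^2}^{t_0}\|V_0(t)\|_{L^6(B_r(x_0))}^2\dd t=0.
\end{equation}

\begin{prop}[Flat zeros spread backward in time]\label{prop.flat}
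There is $\eps_0>0$, depending only on $\beta,N_1,N_2,b,g$, with the following property. Let $(x_0,t_0)$ be admissible, and suppose that
\begin{equation}\label{flat}
\limsup_{r\to0}\frac1{r^2}\fint_{B_r(x_0)}u(t_0)<\eps_0\qquad\text{or}\qquad\lim_{r\to0}\frac{|B_r(x_0)\setminus Z(t_0)|}{r^3}=0.
\end{equation}
Then there is $\tau_0>0$ such that $u(t_0-\tau)=0$ a.e.\ in $B_{\sqrt\tau}(x_0)$ for all $\tau\in(0,\tau_0]$.
\end{prop}

\begin{proof}
We take $x_0=0$ and write $\tau=t_0-t$. Balls with no indicated center are centered at $0$. The constants $\delta$ and $\eps$ below will be fixed in this order, depending only on $\beta,N_1,N_2,b,g$. The choice of $\eps$ determines $\eps_0$.

\medskip
\paragraph{\bf Smallness near the vertex.}
Let $\eps\in(0,1)$. For small $r_0>0$, put
\[
r_j=4^{-j}r_0,\qquad A=|B_2|\,r_0^{-4},\qquad X_j=Ar_j^7+\eps r_j^5.
\]
Let $I_j$ be the interval of Lemma~\ref{lem.back} for $r=r_j$ and $X=X_j$. Its length is $\theta/((1+\eps)r_j^{-2}+A)$, so $I_{j+1}\subset I_j$. We claim that
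\begin{equation}\label{ind}
\sup_{I_j}\int_{B_{2r_j}}u\le X_j\qquad\text{for all }j\ge0.
\end{equation}
For $j=0$ this follows from $u\le1$. Assume \eqref{ind} for some $j$. The second hypothesis of Lemma~\ref{lem.back} follows from \eqref{adm}, if $r_0$ is small. Under the two alternatives in \eqref{flat}, and for small $r_0$, H\"older's inequality bounds $\int_{B_{2r_j}}u(t_0)^{2/3}$ by
\[
C(\eps_0/\eps)^{2/3}r_jX_j^{2/3}\qquad\text{and}\qquad|B_{2r_j}\setminus Z(t_0)|^{1/3}X_j^{2/3},
\]
respectively. So the third hypothesis holds if $\eps_0/\eps$ and $r_0$ are small, independently of $j$. Since $4^{-7}X_j\le X_{j+1}$, the lemma proves \eqref{ind} for $j+1$.

For large $j$ we have $X_j\le2\eps r_j^5$ and $|I_j|\ge\theta r_j^2/3$. Given a small $\tau$, we choose $r_j$ comparable to $\sqrt\tau$, with $2r_j\ge7\sqrt\tau$ and $|I_j|\ge\tau$. This gives $\tau_0>0$ such that
\begin{equation}\label{vertex}
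\int_{B_{7\sqrt\tau}}u(t_0-\tau)\le C\eps\,\tau^{5/2}\qquad\text{for }0<\tau\le\tau_0.
\end{equation}

\medskip
\paragraph{\bf The barrier.}
Let $\delta\in(0,1)$, $\Lambda=\Lambda_\delta/\delta$, and $\gamma(t)=\|V_0(t)\|^2_{L^6(B_{7\sqrt\tau})}$. By \eqref{adm}, we may decrease $\tau_0$ so that $41\sqrt{\tau_0}\le1$, $B_{8\sqrt{\tau_0}}\Subset\Omega$, and
\begin{equation}\label{gamma}
\Lambda\int_{t_0-\tau}^{t_0}\gamma\le\sqrt\tau\qquad\text{for }0<\tau\le\tau_0.
\end{equation}
Then $\Gamma(\tau):=\Lambda\int_0^\tau\sqrt s\,\gamma(t_0-s)\dd s$ satisfies $0\le\Gamma(\tau)\le\tau$. For $R\in[40,41]$ define
\[
\Omega_R(t)=\{x:|x|^2<R\tau-\Gamma(\tau)\},\qquad\cX(R)=\sup_{0<\tau\le\tau_0}\tau^{-5/2}\int_{\Omega_R(t)}u(t).
\]
We have $B_{\sqrt\tau}\subset\Omega_R(t)\subset B_{7\sqrt\tau}$, so $\cX(41)\le C\eps$ by \eqref{vertex}. Our goal is $\cX(40)=0$.

Fix $R$ and $\kappa>0$ with $40\le R-\kappa<R+\kappa\le41$. Write $\cX=\cX(R+\kappa)$, and suppose that
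\begin{equation}\label{X.small}
0<\cX\le\eps_\delta(\kappa/200)^5.
\end{equation}
We use the test function
\[
\psi=\tau^{-7}d^{10},\qquad d(x,t)=\tau^{-1/2}\big(R\tau-\Gamma(\tau)-|x|^2\big)_+.
\]
The function $d$ is $13$-Lipschitz in $x$. On $\Omega_R(t)$ it holds that
\[
d\le41\sqrt\tau\le1,\qquad|\pa_td|\le C\tau^{-1/2}+\Lambda\gamma,\qquad|D^j\psi|\le C\psi d^{-j}\quad(j\le3).
\]
With $z=d/\sqrt\tau$, we have $|x|^2\ge\tau(R-1-z)$ on $\Omega_R(t)$. A direct computation then gives
\[
\pa_t\psi+\Delta\psi\ge\frac\psi{d^2}\Big(12z^2-10(R+42)z+360(R-1)\Big)+10\Lambda\gamma\frac\psi d.
\]
The minimum of the bracket over $z\in\R$ is $360(R-1)-\frac{25}{12}(R+42)^2$. This is concave in $R$ and exceeds $31$ at $R=40$ and $R=41$. Hence
\[
\pa_t\psi+\Delta\psi\ge\psi\,(d^{-2}+\Lambda\gamma d^{-1}).
\]
The term with $\Lambda$ comes from the motion $\Gamma$ of the boundary, and it will absorb the drift.

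For $t_0-\tau_0\le t'<t''<t_0$, put
\[
\cG=\int_{t'}^{t''}\!\!\int_{\Omega_R(t)}u\psi\Big(\frac1{d^2}+\frac{\Lambda\gamma}d\Big),\qquad\cF=\int_{t'}^{t''}\!\!\int_{\Omega_R(t)}\psi\,\ff_d,\qquad\mathcal M(t)=\int u(t)\psi(t).
\]
These quantities are finite. Since $\psi$ is absolutely continuous in time, \eqref{mass} yields
\begin{equation}\label{barrier}
\mathcal M(t')+\cG\le\mathcal M(t'')+C_1\cF,
\end{equation}
with $C_1$ independent of $\delta$.

\medskip
\paragraph{\bf Absorbing the flux.}
Let $\lambda=(2\cX/\eps_\delta)^{1/5}$, and let $\cF_0$ be the part of $\cF$ that comes from the layer $\{d<600\lambda\sqrt\tau\}$. We estimate $\cF-\cF_0$ by summing \eqref{small.H} over balls of radius comparable to $d$.

Fix Lipschitz functions $\chi,\chi_0$ with values in $[0,1]$. We require that $\chi=1$ on $[100,400]$, $\chi=0$ outside $[80,420]$, $\chi_0=0$ on $[0,1]$, and $\chi_0=1$ on $[2,\infty)$. For $r\in2^{\mathbb Z}$ and $y\in\R^3$, set
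\[
\omega_{r,y}(t)=\tau^{-7}r^7\,\chi\Big(\frac{d(y,t)}r\Big)\chi_0\Big(\frac r{\lambda\sqrt\tau}\Big),\qquad
\overline\omega_{r,y}(t)=\tau^{-7}r^7\,\mathbf 1_{\{80r\le d(y,t)\le420r\}}.
\]
Only finitely many $r$ give a nonzero $\omega_{r,y}$ on $[t',t'']$. Where $\overline\omega_{r,y}>0$, we have $r\le\sqrt\tau$ and $41r\le d\le459r$ on $B_{3r}(y)$. In particular, $B_{3r}(y)\subset\Omega_R(t)$ and $\gamma_r\le\gamma$ there. The weights have four further properties.

First, the bound on $\pa_td$ gives $|\omega_{r,y}'|\le C\overline\omega_{r,y}(r^{-2}+\Lambda\gamma r^{-1})$.

Second, on the support of $\omega_{r,y}$ we have $r\ge\lambda\sqrt\tau$. Therefore $\int_{B_{3r}(y)}u\le\cX\tau^{5/2}\le\frac12\eps_\delta r^5$, and Lemma~\ref{lem.small}(2) applies.

Third, a given $x$ lies in $B_{3r}(y)$ with $\overline\omega_{r,y}>0$ only for the boundedly many $r$ with $41r\le d(x,t)\le459r$. Hence, if $f_r$ is any of $\ff_r$, $u$, $u/r$, $u/r^2$, then
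\begin{equation}\label{upper}
\sum_r\int_{\R^3}\overline\omega_{r,y}\int_{B_{3r}(y)}f_r\dd x\dd y\le C\int_{\Omega_R(t)}\psi f_d\dd x.
\end{equation}

Fourth, if $d(x,t)\ge600\lambda\sqrt\tau$, choose $r$ with $150r\le d(x,t)<300r$. Then $\omega_{r,y}=\tau^{-7}r^7$ for all $y\in B_r(x)$. Consequently,
\begin{equation}\label{lower}
\cF-\cF_0\le C\sum_r\int_{\R^3}\int_{t'}^{t''}\omega_{r,y}\int_{B_r(y)}\ff_r\dd x\dd t\dd y.
\end{equation}

We multiply \eqref{small.H}, for the ball centered at $y$, by $\omega_{r,y}$ and integrate in time. Since $H\ge0$, the term with $H'$ is at most
\[
\omega_{r,y}(t'')H(t'')+\int_{t'}^{t''}|\omega_{r,y}'|H\dd t.
\]
Now we insert $H\le\delta\int_{B_{3r}(y)}u$ and $\Lambda_\delta=\delta\Lambda$, integrate in $y$, and sum over $r$. By \eqref{upper} and \eqref{lower},
\[
\cF\le\cF_0+C_2\delta\big(\mathcal M(t'')+\cG+\cF\big),
\]
with $C_2$ independent of $\delta$. We fix $\delta$ so that $2C_2\delta\le1$ and $2C_1C_2\delta\le1$. From now on, constants may depend on this $\delta$. We obtain $C_1\cF\le2C_1\cF_0+\mathcal M(t'')+\cG$, and \eqref{barrier} becomes
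\begin{equation}\label{absorbed}
\mathcal M(t')\le2\mathcal M(t'')+2C_1\cF_0.
\end{equation}
Note that $\psi\le C\tau^{-2}$, so $\mathcal M(t'')\le C\cX\,(t_0-t'')^{1/2}\to0$ as $t''\to t_0$.

\medskip
\paragraph{\bf The boundary layer.}
We claim that, for $0<\sigma\le\tau_0$,
\begin{equation}\label{crude}
\int_{t_0-\sigma}^{t_0-\sigma/2}\int_{\Omega_R(t)}\ff_{\sqrt\tau}\le C\kappa^{-5}\cX\sigma^{5/2}.
\end{equation}
Divide the time interval into at most $C/\kappa$ intervals $I$, on each of which the monotone function $41\tau+\Gamma(\tau)$ varies by at most $\kappa\sigma/4$. Let $r=\kappa\sqrt\sigma/200$. For each $I$, cover $\bigcup_{t\in I}\Omega_R(t)$ by at most $C\kappa^{-3}$ balls $B_r(y)$ that meet this set. For $x\in B_{2r}(y)$ and $t\in I$ we have
\[
|x|^2<R\tau-\Gamma(\tau)+\frac{\kappa\sigma}4+6r\sqrt{41\sigma}+9r^2\le(R+\kappa)\tau-\Gamma(\tau),
\]
that is, $B_{2r}(y)\subset\Omega_{R+\kappa}(t)$. By \eqref{X.small}, Lemma~\ref{lem.small}(1) applies with $X=\cX\sigma^{5/2}$. Together with \eqref{gamma}, it gives $\int_I\int_{B_r(y)}\ff_r\le C\kappa^{-1}X$. Since $\ff_{\sqrt\tau}\le\ff_r$, summation proves \eqref{crude}.

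In the layer $\{0<d<600\lambda\sqrt\tau\}$ it holds that
\[
\psi\,\ff_d\le C\tau^{-7}d^{10}(\sqrt\tau/d)^4\,\ff_{\sqrt\tau}\le C\lambda^6\tau^{-2}\,\ff_{\sqrt\tau}.
\]
Let $\tau'=t_0-t'$. Summing \eqref{crude} over $\sigma=2^{-j}\tau'$, $j\ge0$, we get
\[
\cF_0\le C\lambda^6\kappa^{-5}\cX\sqrt{\tau'}\le C\kappa^{-5}\cX^2\sqrt{\tau'},
\]
because $\lambda^6=C\cX^{6/5}$ and $\cX\le1$.

\medskip
\paragraph{\bf Iteration.}
We let $t''\to t_0$ in \eqref{absorbed} and use that $\psi\ge\kappa^{10}\tau^{-2}$ on $\Omega_{R-\kappa}(t)$. It follows that
\[
\cX(R-\kappa)\le C\kappa^{-15}\cX(R+\kappa)^2
\]
under condition \eqref{X.small}. This is also trivially true if $\cX(R+\kappa)=0$. Thus the numbers $x_k=\cX(40+2^{-k})$ satisfy
\[
x_{k+1}\le C\,2^{15k}x_k^2\qquad\text{whenever }x_k\le c\,2^{-5k}.
\]
We finally fix $\eps$ so small that $x_0\le c$ and $Cx_0\le2^{-15}$. By induction, $x_k\le2^{-15k}x_0$ for all $k$. Hence $\cX(40)=0$, and the proposition is proved.
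\end{proof}

We turn to the proof of Thm.~\ref{thm.main}. By symmetry, we only consider $Z(t)$.

\medskip
\paragraph{\bf Almost every zero is flat.}
Choose a Borel set $\cT\subset(0,T)$ of full measure such that, for $t\in\cT$,
\begin{itemize}
\item $u(t)\in H^2(\Omega)\subset C(\overline\Omega)$ and $u(t)^{1/4}\in H^1_{\rm loc}(\Omega)$;
\item $t$ is a Lebesgue point of $\|V_0\|^2_{L^6(\Omega)}$.
\end{itemize}
This is possible by Prop.~\ref{prop.ent}(2). The second condition makes $(x,t)$ admissible for every $x\in\Omega$. On $\Omega\times\cT$ we use the representative $u(x,t)=\lim_{r\to0}\fint_{B_r(x)}u(t)$, which is a Borel function. Consider the Borel set
\[
\Sigma=\Big\{(x,t)\in\Omega\times\cT:\ u(x,t)=0,\ \limsup_{r\to0}r^{-2}\fint_{B_r(x)}u(t)>0\Big\},
\]
with time sections $\Sigma(t)$. We claim that
\begin{equation}\label{sigma}
\cH^2(\Sigma(t))=0\qquad\text{for all }t\in\cT.
\end{equation}
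Let $w=u(t)^{1/4}$. For any $f\in L^1_{\rm loc}$, one has $r^{-2}\int_{B_r(x)}|f|\to0$ at $\cH^2$-a.e.\ $x$~\cite[Section~2.4.3]{EvG92}. Let $x\in Z(t)$ be such a point for $f=|\nabla w|^2$. Then
\[
r\Big(\fint_{B_r(x)}|\nabla w|^2\Big)^{1/2}=o(r^{1/2}).
\]
We sum Poincar\'e's inequality over dyadic radii and use that $w$ is continuous with $w(x)=0$. This gives $\fint_{B_r(x)}w=o(r^{1/2})$. The Sobolev--Poincar\'e inequality then yields $\fint_{B_r(x)}w^4=o(r^2)$, so $x\notin\Sigma(t)$. This proves \eqref{sigma}.

\medskip
\paragraph{\bf Exclusion of fronts.}
Let $Q=L\times Q'\subset\Omega$ be a closed cube with sides parallel to the axes, where $L\subset\R$ and $Q'\subset\R^2$. Let $\mathcal N\subset Q'\times\cT$ be the image of $\Sigma\cap(Q\times\cT)$ under the projection $(x_1,x',t)\mapsto(x',t)$. As a projection of a Borel set, $\mathcal N$ is Lebesgue measurable. Its time sections are null by \eqref{sigma}, so $|\mathcal N|=0$.

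Fix $x'\in Q'$ and a rational $s\in L$. Let $\mathcal E$ be the set of $t\in\cT$ such that $(x',t)\notin\mathcal N$, $u(s,x',t)>0$, and $u(\cdot,x',t)$ has a zero in $L$. For $t\in\mathcal E$, let $\varrho(t)>0$ be the distance from $s$ to the nearest such zero.

This zero does not belong to $\Sigma(t)$, so Prop.~\ref{prop.flat} applies to it. At every earlier time $t'\in\cT$ close enough to $t$, the continuous function $u(t')$ therefore vanishes in the ball of radius $\sqrt{t-t'}$ around it. Hence
\[
\varrho(t')\le\varrho(t)-\sqrt{t-t'}\qquad\text{for all }t'\in\mathcal E\text{ with }t-t'>0\text{ sufficiently small}.
\]
By Lemma~\ref{lem.saks}, $\mathcal E$ is a null set.

Now consider the Borel set of all $(x',t)\in Q'\times\cT$ with
\[
\min_Lu(\cdot,x',t)=0<\max_Lu(\cdot,x',t).
\]
After removing $\mathcal N$, each of its sections with fixed $x'$ is a countable union of sets $\mathcal E$. By Fubini's theorem, it is null. So, for a.e.\ $t$, the function $\mathbf 1_{Z(t)}$ is constant on almost every segment of $Q$ parallel to the $x_1$-axis. The same holds for the other two directions, and hence $\nabla\mathbf 1_{Z(t)}=0$ in the interior of $Q$, in the sense of distributions.

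The interiors of countably many such cubes cover the connected set $\Omega$. Thus, for a.e.\ $t$, either $|Z(t)|=0$ or $u(t)\equiv0$. The second case is excluded by $\overline u>0$, so
\begin{equation}\label{ae}
|Z(t)|=0\qquad\text{for a.e.\ }t\in(0,T).
\end{equation}

\medskip
\paragraph{\bf Conclusion.}
The conclusion of Prop.~\ref{prop.flat} contradicts \eqref{ae}. Therefore both alternatives in \eqref{flat} fail at \emph{every} admissible point.

By Lemma~\ref{lem.adm}, for every $t\in(0,T]$ and a.e.\ $x$, the point $(x,t)$ is admissible. So almost no point is a density point of $Z(t)$, and (1) follows from Lebesgue's density theorem.

All points of $\Omega\times\cT$ are admissible. If $\vel=0$ and $G=0$, then $V_0=0$, and all points of $\Omega\times(0,T]$ are admissible. This proves (3).

In particular, $Z(t)=\Sigma(t)$ for $t\in\cT$, and \eqref{sigma} gives $\cH^2(Z(t))=0$. Finally, $m(u(t))$ is continuous and positive on the open set $\Omega\setminus\mathcal P(t)$. For a.e.\ $t$ we may take $\Psi=\Xi/m(u)$ in \eqref{eq.red}, with any $\Xi\in C_c^\infty(\Omega\setminus\mathcal P(t);\R^3)$. This shows that $\nabla\Delta u=Y/m(u)\in L^2_{\rm loc}(\Omega\setminus\mathcal P(t))$. In the original variables, it follows that $\mu(t)\in H^1_{\rm loc}(\Omega\setminus\mathcal P(t))$ and $\bJ=-m(u)\nabla\mu$. This proves (2), and with it Thm.~\ref{thm.main}.\qed

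\begin{proof}[Proof of Cor.~\ref{cor.unif}]
Suppose the claim fails. Then there are solutions $u_k$ obeying the stated bounds, and times $t_k\to t\in[t_1,T]$, such that $|\{m(u_k(t_k))\le1/k\}|>\eta$. By the Aubin--Lions lemma, a subsequence converges strongly in $C([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))$ to some $u$. We may assume that $\Delta u_k$, $\bJ_k$, $\vel_k$ and $G_k$ converge weakly. This suffices to pass to the limit in \eqref{weak.u} and \eqref{weak.J}, so $u$ is a weak solution with $0<\overline u<1$. Since $m(u_k(t_k))\to m(u(t))$ in $L^2(\Omega)$, we get $|\mathcal P(t)|\ge\eta$. This contradicts Thm.~\ref{thm.main}(1).
\end{proof}

\appendix

\section{Proof of Prop.~\ref{prop.ent}}\label{app.entropy}

The computation follows~\cite{DGG98,BDGG98}. We give the details because we need it for every weak solution, at the endpoint exponent, and for a mobility that also vanishes at $u=1$.

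\medskip\noindent
{\em Step 1: A general entropy inequality.}
Let $S\in C^4([0,1])$ be concave, and set $h=-mS''\ge0$ and $k=mS'$. Since $\pa_tu\in L^2(0,T;(H^1(\Omega))')$, the chain rule gives
\[
\ddt\int S(u)\varphi=\int(Y+uV-\nabla u)\cdot\nabla(S'(u)\varphi).
\]
For a.e.\ $t$ we have $u\in H^2(\Omega)\subset W^{1,6}(\Omega)$, so $\nabla(S'(u)\varphi)\in H^1$ is admissible in \eqref{eq.red}. Thus
\[
I_4:=\int Y\cdot\nabla(S'(u)\varphi)=\int\Delta u\,\Div(h\varphi\nabla u)-\int\Delta u\,\big(k'\nabla u\cdot\nabla\varphi+k\Delta\varphi\big).
\]
The integrations by parts below are justified by mollifying $u$.

For a compactly supported field $\Xi$, one has $\int\Delta u\Div\Xi=\int D^2u:\nabla\Xi$. We take $\Xi=h\varphi\nabla u$ and add one third of the left-hand side to two thirds of the right-hand side. With
\[
\mathsf A=\tfrac13(\Delta u)^2+\tfrac23|D^2u|^2,\qquad\mathsf W=\Div(|\nabla u|^2\nabla u)=|\nabla u|^2\Delta u+2D^2u\nabla u\cdot\nabla u,
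\]
this gives
\[
\int\Delta u\,\Div(h\varphi\nabla u)=\int\varphi\Big(h\mathsf A+\frac{h'}3\mathsf W\Big)+\frac13\int h\big(\Delta u\nabla u+\nabla|\nabla u|^2\big)\cdot\nabla\varphi.
\]
Let $\alpha\in[0,1]$, $\eps\in(0,1)$, and $\sigma=u+\eps$. In functions of $s$, we write $\sigma=s+\eps$. Since $|\mathsf W|\le3|\nabla u|^2\sqrt{\mathsf A}$, we have
\[
h\mathsf A-\frac{2\alpha h}{3\sigma}\mathsf W\ge-\frac{\alpha^2h}{\sigma^2}|\nabla u|^4.
\]
The remaining multiple of $\mathsf W$ has coefficient $f=\frac13h'+\frac{2\alpha}3h/\sigma$, and
\[
\int\varphi f\,\mathsf W=-\int\varphi f'|\nabla u|^4-\int f|\nabla u|^2\nabla u\cdot\nabla\varphi.
\]
In the other terms containing derivatives of $\varphi$, we remove the second derivatives of $u$ by one integration by parts. For this we use $\Delta u\nabla u=\Div(\nabla u\otimes\nabla u)-\frac12\nabla|\nabla u|^2$. The result is
\begin{align}\label{I4}
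I_4\ge{}&\int\varphi\,(\mathcal L_\alpha h)|\nabla u|^4-C\int\Big(|h'|+\frac{\alpha h}\sigma+|k''|\Big)|\nabla u|^3|\nabla\varphi|\\
&-C\int\Big((h+|k'|)|\nabla u|^2|D^2\varphi|+|k||\nabla u||D^3\varphi|\Big),\notag
\end{align}
where
\[
\mathcal L_\alpha h=-\frac{h''}3-\frac{2\alpha}3\Big(\frac h\sigma\Big)'-\frac{\alpha^2h}{\sigma^2}.
\]
For the other terms, Young's inequality gives
\begin{align}\label{I2}
\int(uV-\nabla u)\cdot\nabla(S'(u)\varphi)\ge{}&\frac12\int|S''||\nabla u|^2\varphi+\int S\Delta\varphi\\
&-\int\Big(u^2|S''||V|^2\varphi+u|S'||V||\nabla\varphi|\Big).\notag
\end{align}
The choices $S(s)=\pm s$, for which $h=0$ and $k=\pm m$, prove \eqref{mass.0}.

\medskip\noindent
{\em Step 2: Regularized power entropies.}
The operator $\mathcal L_\alpha$ is linear, and
\[
\mathcal L_\alpha\sigma^j=P(j)\sigma^{j-2},\qquad P(j)=-\tfrac13(j-1)(j+2\alpha)-\alpha^2.
\]
For $\alpha\in\{\frac13,\frac12\}$ we have
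\[
P(-\alpha)=\tfrac13\alpha(1-2\alpha)\ge0,\qquad P(-1-\alpha)<0,\qquad P(1)<0.
\]
Let $w(s)=\sigma-a_1-a_2\sigma^{2+\alpha}$, where
\[
a_2=\big((1+\eps)^{2+\alpha}-\eps^{2+\alpha}\big)^{-1}\in[\tfrac18,1],\qquad a_1=\eps-a_2\eps^{2+\alpha}>0.
\]
Then $w(0)=w(1)=0$ and $cs^\alpha\le-w''\le C$. Hence $cs(1-s)\le w\le Cs(1-s)$ and $|w'|\le C$. The function
\[
h_\eps=\sigma^{-1-\alpha}w=\sigma^{-\alpha}-a_1\sigma^{-1-\alpha}-a_2\sigma
\]
is nonnegative and satisfies $\mathcal L_\alpha h_\eps\ge\frac13\alpha(1-2\alpha)\sigma^{-2-\alpha}$.

Define $S^\eps$ by $(S^\eps)''=-h_\eps/m$, $(S^\eps)'(1)=0$ and $S^\eps(0)=0$. Since $h_\eps$ is smooth and vanishes at both endpoints, $S^\eps\in C^4([0,1])$. Uniformly in $\eps$,
\[
c\sigma^{-1-\alpha}\le-(S^\eps)''\le C\sigma^{-1-\alpha},\qquad0\le(S^\eps)'\le C\sigma^{-\alpha},\qquad0\le S^\eps\le Cs^{1-\alpha}.
\]
From $k'=m'S'-h$ we also obtain
\[
|k|\le C\sigma^{1-\alpha},\qquad h_\eps+|k'|\le C\sigma^{-\alpha},\qquad|h_\eps'|+|k''|\le C\sigma^{-1-\alpha}.
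\]
Therefore \eqref{I4} and \eqref{I2} give
\begin{align}\label{ent.eps}
\ddt\int S^\eps(u)\varphi\ge{}&\int\varphi\Big(c\sigma^{-1-\alpha}|\nabla u|^2+\tfrac13\alpha(1-2\alpha)\sigma^{-2-\alpha}|\nabla u|^4\Big)\\
&-C\int\sigma^{1-\alpha}\Big(|\Delta\varphi|+|V|^2\varphi+|V||\nabla\varphi|+|\nabla u||D^3\varphi|\Big)\notag\\
&-C\int\Big(\sigma^{-\alpha}|\nabla u|^2|D^2\varphi|+\sigma^{-1-\alpha}|\nabla u|^3|\nabla\varphi|\Big).\notag
\end{align}

\medskip\noindent
{\em Step 3: The limit $\eps\to0$.}
For a cutoff $\zeta$, we have
\[
\int\zeta^4\sigma^{-2}|\nabla u|^4=\int\sigma^{-1}\Div(\zeta^4|\nabla u|^2\nabla u).
\]
Young's inequality turns this into the Lions--Villani estimate~\cite{LV95}
\[
\int\zeta^4\sigma^{-2}|\nabla u|^4\le C\int\big(\zeta^4|D^2u|^2+\sigma^2|\nabla\zeta|^4\big).
\]
Thus $u^{-1/2}|\nabla u|\in L^4(0,T;L^4_{\rm loc}(\Omega))$. Since $\alpha\le\frac12$, all error terms in \eqref{ent.eps} have an integrable majorant that does not depend on $\eps$. Integration in time therefore bounds the dissipation in \eqref{ent.eps} uniformly in $\eps$.

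For $\alpha=\frac12$, this is a bound for $\nabla(u+\eps)^{1/4}$ in $L^2(0,T;L^2_{\rm loc}(\Omega))$, which proves (2).

For $\alpha=\frac13$, it bounds $\nabla(u+\eps)^{1/3}$ and $\nabla(u+\eps)^{5/12}$, and gives the regularity stated in (3). Moreover, $S^\eps$ converges uniformly to a function $S^{(1)}$ with $S^{(1)}(0)=(S^{(1)})'(1)=0$ and $-(S^{(1)})''$ comparable to $s^{-4/3}$. Hence $S^{(1)}$ is comparable to $s^{2/3}$. By monotone and dominated convergence, \eqref{ent.eps} holds for $S^{(1)}$ with $\sigma$ replaced by $u$.

Finally, let $(S^{(2)})''=-1/b$ and $S^{(2)}(0)=(S^{(2)})'(1)=0$, so that $0\le S^{(2)}\le Cs$. Here $h=s(1-s)$ and $\mathcal L_0h=\frac23$. By \eqref{I4} with $\alpha=0$ and \eqref{I2}, this entropy produces the dissipation $\frac23\int\varphi|\nabla u|^4$. Its error terms are $C\int u|\Delta\varphi|$ and, since $u\le1$, terms bounded by the last two lines of \eqref{ent.K} with $K=1$. Thus $S_K=S^{(1)}+KS^{(2)}$ satisfies \eqref{ent.K}.\qed

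\section{Auxiliary results}\label{app.aux}

The first lemma is an elementary form of the classical fact that a function cannot have an infinite one-sided derivative on a set of positive measure~\cite{Saks37}.

\begin{lemma}\label{lem.saks}
Let $\mathcal E\subset\R$ and let $\varrho:\mathcal E\to[0,M]$. Suppose that every $t\in\mathcal E$ has a number $\tau(t)>0$ such that $\varrho(t')\le\varrho(t)-\sqrt{t-t'}$ for all $t'\in\mathcal E\cap(t-\tau(t),t)$. Then $|\mathcal E|=0$.
\end{lemma}

\begin{proof}
It suffices to consider $\mathcal E_0=\{t\in\mathcal E\cap I:\tau(t)>1/n\}$, where $I$ is an interval of length $1/n$. For $t_1<\dots<t_k$ in $\mathcal E_0$ we have $\sum_i\sqrt{t_{i+1}-t_i}\le M$. A maximal $h$-separated subset of $\mathcal E_0$ thus has at most $1+M/\sqrt h$ elements. So the outer measure of $\mathcal E_0$ is at most $2h(1+M/\sqrt h)$, and we let $h\to0$.
\end{proof}

\begin{lemma}\label{lem.adm}
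For a.e.\ $x_0\in\Omega$, condition \eqref{adm} holds for every $t_0\in(0,T]$.
\end{lemma}

\begin{proof}
Let $\mathsf M$ be the Hardy--Littlewood maximal operator in space. Extend $V_0$ by zero, and set $f=(\mathsf M(V_0^6))^{1/3}$. The weak $(1,1)$ estimate for $\mathsf M$ implies Kolmogorov's inequality
\[
\int_\Omega f(x,t)\dd x\le C|\Omega|^{2/3}\|V_0(t)\|_{L^6(\Omega)}^2.
\]
Hence $f(x_0,\cdot)\in L^1(0,T)$ for a.e.\ $x_0$. Since $r^{-1}\|V_0(t)\|^2_{L^6(B_r(x_0))}\le Cf(x_0,t)$, the claim follows from the absolute continuity of the integral.
\end{proof}

\end{document}
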